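\documentclass[10pt]{extarticle}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Claim}{Claim}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\z}{\mathbf z}
\DeclareMathOperator{\cost}{cost}

\begin{document}

\title{Collinear points in geometric Ramsey theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1973, Erd\H os, Graham, Montgomery, Rothschild, Spencer and Straus colored every Euclidean space with four colors so that no three collinear points with unit gaps are monochromatic. We show that three colors are not enough. More generally, for every three-point set $T$, every $3$-coloring of a space of large dimension contains a monochromatic copy of $T$. The same holds for $4$-colorings, with at most four exceptions up to similarity. The main step is to prove that if a collinear triple can be avoided with $r$ colors in all dimensions, then it can be avoided by an $r$-coloring that depends only on the distance from the origin. We also show that every $2$-coloring of a space of large dimension contains four monochromatic collinear points with unit gaps.
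\end{abstract}

\textbf{Key words:} Euclidean Ramsey theory, spherical colorings, arithmetic progressions

\textbf{Mathematics Subject Classification:} 05D10, 52C10

\section{Introduction}

\textit{Euclidean Ramsey theory} asks which finite sets appear in one color whenever the space is colored. Following Erd\H os, Graham, Montgomery, Rothschild, Spencer and Straus~\cite{EGMRSS}, we write $\R^n\xrightarrow{r}A$ if each $r$-coloring of $\R^n$ has a monochromatic isometric copy of $A$. A set is \textit{Ramsey} if for every $r$ this happens in some dimension. All non-degenerate triangles are Ramsey~\cite{FR}, and a classification of Ramsey sets has recently been announced~\cite{OAI}.

For a set that is not Ramsey, the next question is how many colors are needed to avoid it in all dimensions. The basic example is $l_m$, the set of $m\ge3$ collinear points with unit gaps.

\begin{Theorem}[Erd\H os et al.~\cite{EGMRSS}]\label{old}
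For every $n$, the space $\R^n$ has a $4$-coloring with no monochromatic $l_3$, a $3$-coloring with no monochromatic $l_4$, and a $2$-coloring with no monochromatic $l_6$.
\end{Theorem}

These colorings are \textit{spherical}: the color of $\x$ depends only on $|\x|$. The later constructions for asymmetric versions of the problem~\cite{CW,CMY2,LY} build on the same idea. In the opposite direction, $\R^3\xrightarrow{2}T$ for every three-point set $T$~\cite{EGMRSS}, and Currier, Moore and Yip~\cite{CMY} proved that $\R^2\xrightarrow{2}l_3$. Hoff, Hu and Liu~\cite{HHL} found an $l_3$ in the third color of every $3$-coloring of the plane whose first two colors avoid the unit distance, along with several two-color results in higher dimensions. As far as we know, it has been open since 1973 whether three colors suffice to avoid $l_3$ in all dimensions. We prove that they do not.

\begin{Theorem}\label{three}
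For every three-point set $T$, there exists $n$ such that $\R^n\xrightarrow{3}T$. In particular, the least number of colors that avoids $l_3$ in all dimensions is exactly $4$.
\end{Theorem}

Up to similarity, a collinear triple has the form $T_\mu=\{0,\mu,1\}$ with $1/2\le\mu<1$. Throughout the paper, $\lambda=1-\mu$. Straus~\cite{Str} showed that $16$ colors suffice to avoid any $T_\mu$, and the survey~\cite{GT} asks whether this is optimal. It is not, but the four colors that work for $l_3$ almost never suffice.

\begin{Theorem}\label{four}
If $\lambda\notin\{\mu,\mu^{3/2},\mu^2,\mu^3\}$, then there exists $n$ such that $\R^n\xrightarrow{4}T_\mu$. On the other hand, for all $\mu$ and $n$, some $12$-coloring of $\R^n$ has no monochromatic copy of $T_\mu$.
\end{Theorem}

If $\y=\lambda\x+\mu\z$, then $\lambda|\x|^2+\mu|\z|^2-|\y|^2=\lambda\mu|\z-\x|^2$. So the squared norms of the points in a copy of $T_\mu$ satisfy
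\begin{equation}\label{eq}
\lambda x+\mu z-y=\lambda\mu .
\end{equation}
Both theorems rest on the fact that this is the only obstruction. In other words, spherical colorings are optimal.

\begin{Theorem}\label{transfer}
For all $r$ and $\mu$, there exists $n$ with $\R^n\xrightarrow{r}T_\mu$ if and only if every $r$-coloring of $\R$ has a monochromatic solution of \eqref{eq}, where $x,y,z$ need not be distinct.
\end{Theorem}

Our proof loosely resembles the strategy that Geh\'er, Sagdeev and T\'oth~\cite{GST} used to find a monochromatic or a rainbow acute triangle in $\R^3$. They start with a local move that respects the coloring, close it under composition, and use conjugations and short steps to show that the closure is very large. Their moves generate a group of isometries. Ours generate a semigroup of triples of words, which we realize in the space one layer of coordinates at a time.

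An argument with a finite group of isometries shows that the second bound in Theorem~\ref{old} is tight as well.

\begin{Theorem}\label{l4}
There exists $n$ such that $\R^n\xrightarrow{2}l_4$.
\end{Theorem}

\noindent\textbf{Paper outline.}
Section~\ref{S2} contains the proof of Theorem~\ref{transfer}, followed by the proofs of Theorems~\ref{three} and~\ref{four}. In Section~\ref{S3}, we recall a theorem of K\v r\'\i\v z and derive Theorem~\ref{l4} from it. Section~\ref{S4} lists the cases that we could not settle.

\section{Three points}\label{S2}

\subsection{Spherical colorings -- proof of Theorem~\ref{transfer}}

If a coloring of $\R$ has no monochromatic solution of \eqref{eq}, then we avoid $T_\mu$ by giving each $\x\in\R^n$ the color of $|\x|^2$. It remains to prove the `if' part.

Let $F$ be the free group on the symbols $[x]$, $x\in\R\setminus\{0\}$, and put $[0]=1$. Let $\sigma\colon F\to\R$ be the homomorphism with $\sigma([x])=x^2$. The \textit{weight} of a triple $P=(P_1,P_2,P_3)\in F^3$ is
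\[
w(P)=\frac{\lambda\sigma(P_1)+\mu\sigma(P_3)-\sigma(P_2)}{\lambda\mu}.
\]
We multiply triples coordinatewise, so their weights add up. A \textit{basic triple} is a triple
\[
\langle\varphi\rangle=([\varphi(0)],[\varphi(\mu)],[\varphi(1)]),
\]
where $\varphi\colon\R\to\R$ is an affine function. Its weight is the square of the slope of $\varphi$. A \textit{constant triple} $(g,g,g)$, $g\in F$, has weight $0$. Let $M$ be the set of all finite products of basic and constant triples. We stress that inverses of basic triples are not allowed as factors.

We need two statements about $M$.

\begin{Proposition}\label{P1}
Suppose that every $\R^n$ has an $r$-coloring with no monochromatic copy of $T_\mu$. Then $F$ has an $r$-coloring in which no triple of $M$ of weight $1$ is monochromatic.
\end{Proposition}

An \textit{edge} of a set $V\subset\R$ is a solution $(x,y,z)\in V^3$ of \eqref{eq} with $x<z$. Note that then $y<z$ as well.

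\begin{Proposition}\label{P2}
For every finite $V\subset\R$, there are elements $g_v\in F$, $v\in V$, such that for each edge $(x,y,z)$ of $V$, the triple $(g_x,g_y,g_z)$ belongs to $M$ and has weight $1$.
\end{Proposition}

First we deduce the theorem. Suppose that every $r$-coloring of $\R$ has a monochromatic solution of \eqref{eq}. By compactness, the same holds for a finite set $V_0$. Fix $D$ larger than its diameter.

Given an $r$-coloring $c$ of $\R$, color each $t\in\R$ by the vector $(c(v+t))_{v\in V_0}$. Gallai's theorem~\cite{GRS} states that for a finite $S\subset\R$, every finite coloring of $\R$ has a monochromatic set $t+kS$ with $k$ a positive integer. Hence there are $t$ and $d\ge D$ such that the layers $V_0+t$, $V_0+t+\mu d$ and $V_0+t+d$ are colored identically. Take a monochromatic solution $(x,y,z)$ in the first layer. Then $(x,y+\mu d,z+d)$ is a monochromatic edge.

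By compactness again, some finite $V$ has a monochromatic edge in each of its $r$-colorings. If $\R^n\xrightarrow{r}T_\mu$ failed for all $n$, then we could color $F$ as in Proposition~\ref{P1} and give each $v\in V$ the color of $g_v$. No edge would be monochromatic, a contradiction.

\medskip

Proposition~\ref{P1} uses the standard device of inserting a minimal idempotent between the letters of a word, familiar from ultrafilter proofs of the Hales--Jewett theorem~\cite{HS}. To our understanding, weighted words over a group play a similar role in~\cite{OAI}. We claim no novelty for this step.

\begin{proof}[Proof of Proposition~\ref{P1}]
Let $W$ be the disjoint union of the colored spaces $\R^n$, $n\ge1$. It is a semigroup under concatenation. The ultrafilters on $W$ form a semigroup $\beta W\supset W$, where
\[
A\in pq\iff\{\mathbf u:\{\mathbf v:\mathbf u\mathbf v\in A\}\in q\}\in p .
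\]
There is an idempotent $e\in\beta W$ such that $G=e(\beta W)e$ is a group with identity $e$, see~\cite[Chapters 1, 2 and 4]{HS}. Every ultrafilter contains exactly one color class, and we give it that color.

Call a triple $(p_1,p_2,p_3)$ of ultrafilters \textit{$s$-good} if for any sets $A_i\in p_i$, there are $\x\in A_1$, $\y\in A_2$, $\z\in A_3$ of the same dimension with $\y=\lambda\x+\mu\z$ and $|\z-\x|^2=s$. Every triple $(p,p,p)$ is $0$-good. By our assumption, no $1$-good triple is monochromatic.

The product of an $s$-good triple $(p_i)$ and an $s'$-good triple $(q_i)$ is $(s+s')$-good. Indeed, given $A_i\in p_iq_i$, we use the first triple to choose points $\mathbf u_i$ with $\{\mathbf v:\mathbf u_i\mathbf v\in A_i\}\in q_i$. Then we use the second triple to choose points $\mathbf v_i$ in these three sets. The concatenations $\mathbf u_i\mathbf v_i$ are as required.

Regard real numbers as elements of $\R^1\subset W$, and define a homomorphism $F\to G$ by $[x]\mapsto(exe)(e0e)^{-1}$. The image of a basic triple $\langle\varphi\rangle$ is the triple $(\varphi(0),\varphi(\mu),\varphi(1))$ multiplied on both sides by triples of the form $(p,p,p)$. So it is $w(\langle\varphi\rangle)$-good. Consequently, the image of every $P\in M$ is $w(P)$-good. It remains to give each element of $F$ the color of its image.
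\end{proof}

To prove Proposition~\ref{P2}, we find an approximate solution and then correct it. The next three claims provide the corrections.

\begin{Claim}\label{C1}
For every $\varepsilon>0$, any two prescribed entries in any two of the three positions can be extended to a triple in $M$ of weight less than $\varepsilon$.
\end{Claim}

\begin{proof}
We write only the entries in the two chosen positions. For $a,b\in\R$, some basic triple has entries $([a],[b])$ and weight at most $(b-a)^2/\lambda^2$. After multiplying by a constant triple, we get $(1,[a]^{-1}[b])$.

Now walk from $a$ to $b$ in $k$ equal steps and multiply the triples obtained for these steps. The product again has entries $(1,[a]^{-1}[b])$, but its weight is at most $(b-a)^2/(k\lambda^2)$. The elements $[a]^{-1}[b]$ include all generators of $F$ and their inverses. So we get $(1,g)$ with arbitrarily small weight for each $g\in F$. One more constant factor gives an arbitrary pair.
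\end{proof}

To each $g\in F$ we assign a function $U_g\colon\R\to\R$ by the rules
\[
U_{[x]}(t)=(t-x)_+-t_+,\qquad U_{gh}=U_g+U_h,
\]
where $t_+=\max(t,0)$. It is continuous and piecewise linear, with integer slopes. The jump of its slope at $x\ne0$ is the total exponent of $[x]$ in $g$. Thus $U_g$ determines $g$ modulo the commutator subgroup.

Put $\|g\|=\int|U_g|\in[0,\infty]$, and call $\|g^{-1}h\|=\int|U_h-U_g|$ the \textit{distance} between $g$ and $h$. For large $L$, we have $U_{[x]}(L)=-x$ and $\int_{-\infty}^LU_{[x]}=x^2/2-Lx$. Hence, if $\|g\|<\infty$, then $U_g$ has compact support and
\begin{equation}\label{sigma}
|\sigma(g)|=\Big|2\int U_g\Big|\le2\|g\|.
\end{equation}

\begin{Claim}\label{C2}
Every $P\in M$ satisfies $\mu\|P_3\|\le\lambda\|P_1\|+\|P_2\|+\lambda\mu\,w(P)/2$.
\end{Claim}

\begin{proof}
It suffices to show that $\lambda U_{P_1}+\mu U_{P_3}-U_{P_2}$ is non-negative and has integral $\lambda\mu\,w(P)/2$. For basic triples, this follows from the convexity of $x\mapsto(t-x)_+$ and the integral computed above. For constant triples it is trivial, and it is preserved by products.
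\end{proof}

Let $N=\{h\in F:(1,1,h)\in M\}$, and write $w(h)$ for the weight of $(1,1,h)$. The set $N$ is closed under products. It is also closed under conjugation, because $M$ contains all constant triples. By Claim~\ref{C2}, we have $\|h\|\le w(h)$ for $h\in N$. Define
\[
\cost(g)=\inf\{w(h): h\in N,\ gh\in N\}\in[0,\infty].
\]

\begin{Claim}\label{C3}
For every $g\in F$, we have $\cost(g)\le8\|g\|/\lambda^2$.
\end{Claim}

\begin{proof}
The cost is subadditive. Indeed, suppose that $h_i$ and $h_i'=g_ih_i$ belong to $N$ for $i=1,2$. Then $h=h_2\cdot(h_2')^{-1}h_1h_2'$ belongs to $N$, its weight is $w(h_1)+w(h_2)$, and $g_1g_2h=h_1'h_2'\in N$.

Next, if $P,P'\in M$ agree in the first two positions, then
\begin{equation}\label{agree}
\cost(P_3'P_3^{-1})\le w(P).
\end{equation}
To see this, use Claim~\ref{C1} to find $R\in M$ of arbitrarily small weight with $R_1=P_1^{-1}$ and $R_2=P_2^{-1}$. Then both $h=P_3R_3$ and $P_3'P_3^{-1}h=P_3'R_3$ belong to $N$.

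Given $a,b\in F$, Claim~\ref{C1} provides triples $A,B\in M$ of arbitrarily small weight with $A_1=1$, $A_3=a$, $B_2=1$ and $B_3=b$. The products $AB$ and $BA$ agree in the first two positions, so $\cost(aba^{-1}b^{-1})=0$ by \eqref{agree}. By subadditivity, $\cost(g)$ depends only on $U_g$.

For $x\in\R$ and $u,v>0$, consider
\[
\tau=\tau(x,u,v)=[x+u+v][x+v]^{-1}[x][x+u]^{-1}.
\]
Let $\varphi(s)=us$ and $\psi(s)=v(s-\mu)/\lambda$. Since $\varphi(0)=\psi(\mu)=0$, the triples
\[
P=\langle x+\varphi\rangle\,([x]^{-1},[x]^{-1},[x]^{-1})\,\langle x+\psi\rangle,
\qquad P'=\langle x+\varphi+\psi\rangle
\]
agree in the first two positions. Moreover, $P_3'P_3^{-1}=\tau$, and both weights are at most $(u+v)^2/\lambda^2$. So \eqref{agree} gives $\cost(\tau^{\pm1})\le(u+v)^2/\lambda^2$.

Assume that $u\le v$. Then $U_\tau$ rises from $0$ with slope $1$ on $[x,x+u]$, stays constant, and returns to $0$ with slope $-1$ on $[x+v,x+v+u]$. We call such a function a \textit{trapezoid}. Its integral is $uv$. For $k=\lceil v/u\rceil$, it is the sum of the functions assigned to $\tau(x+iv/k,u,v/k)$, $0\le i<k$. Therefore,
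\[
\cost(\tau^{\pm1})\le k(2u)^2/\lambda^2\le8uv/\lambda^2=8\|\tau\|/\lambda^2.
\]

Finally, let $\|g\|<\infty$. It is enough to write the positive and the negative part of $U_g$ as finite sums of trapezoids, since their integrals then add up to $\|g\|$. Slice either part horizontally at the heights of all its breakpoints. This splits it into finitely many functions, each of which rises from $0$ to some height $H$ with an integer slope $p$, stays constant on a possibly degenerate interval, and falls to $0$ with an integer slope $-p'$.

Put $u=H/(pp')$. Divide the interval of rise into $p'$ intervals of length $u$, and take each of them $p$ times. Divide the interval of fall into $p$ intervals of length $u$, and take each of them $p'$ times. Any matching between these two lists gives $pp'$ trapezoids with the required sum.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P2}]
Call a family $(g_v)_{v\in V}$ \textit{admissible} if $(g_x,g_y,g_z)\in M$ for every edge. Let $\mathcal C\subset\R^V$ be the set of vectors $(\sigma(g_v))_{v\in V}$ over all admissible families. The product of two admissible families is admissible. For $t>0$, the automorphism $[x]\mapsto[tx]$ of $F$ preserves $M$ and multiplies $\sigma$ by $t^2$. Hence $\mathcal C$ is a convex cone.

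Let $\mathcal O$ be the open set of positive vectors $q\in\R^V$ such that
\begin{equation}\label{tri}
\big|\lambda\sqrt{q_x}-\mu\sqrt{q_z}\big|<\sqrt{q_y}<\lambda\sqrt{q_x}+\mu\sqrt{q_z}
\end{equation}
for every edge. For the vector $q^*_v=v+L$, squaring and using \eqref{eq} turns these inequalities into
\[
\big|\sqrt{x+L}-\sqrt{z+L}\big|<1<\sqrt{x+L}+\sqrt{z+L}.
\]
So $q^*\in\mathcal O$ if $L$ is large. We will show that $\mathcal O$ lies in the closure of $\mathcal C$. A convex set in $\R^V$ contains the interior of its closure, so this gives $q^*\in\mathcal C$. By \eqref{eq}, the corresponding family has weight exactly $1$ on every edge, as desired.

Fix $q\in\mathcal O$ and let $k\ge2$ be an integer. The constants in $O(1)$ below may depend on $\mu$, $V$ and $q$, but not on $k$. For $v\in V$ and an angle $\theta$, put
\[
h_v(\theta)=\prod_{j=1}^{2k}\big[\sqrt{q_v}\cos(\theta+\pi j/k)\big],\qquad h_v=h_v(0).
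\]
Then $\sigma(h_v)=kq_v$.

The distance between $h_v(\theta)$ and $h_v$ is at most $\pi q_v$. Indeed, the order of the factors does not affect the distance, so we may assume that $0\le\theta<\pi/k$. The factors form $k$ pairs $[a],[-a]$, and $U_{[a][-a]}(t)=(|a|-|t|)_+$. Two such pairs, with parameters $a$ and $a'$, are at distance $|a^2-a'^2|$. For corresponding pairs of $h_v(\theta)$ and $h_v$, this is at most $\pi q_v/k$.

For each edge $(x,y,z)$, condition \eqref{tri} gives vectors $\x,\y,\z\in\R^2$ with $\y=\lambda\x+\mu\z$ and with squared norms $q_x,q_y,q_z$. Let $\theta_1,\theta_2,\theta_3$ be their polar angles. Rotations and projections are linear, so
\begin{equation}\label{approx}
P=\big(h_x(\theta_1),h_y(\theta_2),h_z(\theta_3)\big)
\end{equation}
is a product of $2k$ basic triples.

Now we go through $V$ in increasing order and construct an admissible family with each $g_z$ at distance $O(1)$ from $h_z$. If no edge ends in $z$, we put $g_z=h_z$. Otherwise, consider an edge $(x,y,z)$ and its triple \eqref{approx}. Since $x,y<z$, the elements $g_x$ and $g_y$ are already defined. Claim~\ref{C1} gives $R\in M$ of weight less than $1$ with $R_1=P_1^{-1}g_x$ and $R_2=P_2^{-1}g_y$. Both $\|R_1\|$ and $\|R_2\|$ are $O(1)$, and by Claim~\ref{C2} so is $\|R_3\|$. Thus
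\[
PR=(g_x,g_y,\gamma)\in M,
\]
where $\gamma$ is at distance $O(1)$ from $h_z$. The triple stays in $M$ if we replace $\gamma$ by any element of $\gamma N$.

Different edges ending in $z$ may give different elements $\gamma$ and $\gamma'$. Claim~\ref{C3}, applied to $\gamma^{-1}\gamma'$, gives $h\in N$ with $\|h\|\le w(h)=O(1)$ and $\gamma'h\in\gamma N$. So $\gamma'h$ serves both edges, and it is still at distance $O(1)$ from $h_z$. We treat the remaining edges one by one in the same way, and take the resulting element as $g_z$.

The total number of steps does not depend on $k$. By \eqref{sigma}, our admissible family satisfies $\sigma(g_v)=kq_v+O(1)$. Dividing by $k$ and letting $k\to\infty$, we see that $q$ is in the closure of $\mathcal C$. This proves Proposition~\ref{P2}, and with it Theorem~\ref{transfer}.
\end{proof}

\subsection{Counting colors -- proof of Theorems~\ref{three} and~\ref{four}}

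Non-degenerate triangles are Ramsey~\cite{FR}, so by Theorem~\ref{transfer} we only have to study equation \eqref{eq}.

We begin with $l_3$, for which a short argument is available. After rescaling, the equation reads $x+z-2y=2$. Equations of this form were studied over the integers by Bialostocki, Lefmann and Meerdink~\cite{BLM}, and the following observation is essentially theirs.

Suppose that a $3$-coloring of $\R$ has no monochromatic solution. The solutions $(y+1,y,y+1)$ and $(y,y,y+2)$ show that $y$, $y+1$ and $y+2$ always have three different colors. Hence the coloring has period $3$, and there are red numbers $a_i\in\Z+i/3$ for $i=0,1,2$. Their sum $s$ is an integer, and $3a_i\equiv i\pmod3$. Choose $i$ with $s-3a_i\equiv2\pmod3$. Let $y=a_i$, and let $x,z$ be the other two numbers. Then $x+z-2y\equiv2\pmod3$, and shifting $x$ by a multiple of $3$ gives a red solution, a contradiction.

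\medskip

In general, we use Furstenberg's ergodic proof of Roth's theorem~\cite{Fur}. Fix an $r$-coloring of $\R$ and restrict it to the countable field $K=\Q(\mu)$. The additive group of $K$ acts by shifts on the closure of the orbit of this coloring in $\{1,\dots,r\}^K$. Choose an ergodic invariant probability measure on this closure, and let $S_t$, $t\in K$, be the shift operators on $L^2$. For some color, the indicator $f$ of the event that $0$ has this color has mean $\alpha\ge1/r$.

Put $b=\lambda\mu$. All translates of $(b-\mu d,0,b+\lambda d)$ solve \eqref{eq}. So it suffices to find $d\in K$ for which
\[
I(d)=\int S_{b-\mu d}f\cdot f\cdot S_{b+\lambda d}f
\]
is positive.

We write the character group $\widehat K$ of the discrete group $K$ additively. It is a vector space over $K$, with $(s\theta)(t)=\theta(st)$. Let $f_\theta$ be the projection of $f$ onto the eigenspace of $\theta\in\widehat K$. By ergodicity, this eigenspace has dimension at most $1$, and $|f_\theta|$ is a constant $a(\theta)=a(-\theta)$.

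Choose a set $\Theta$ that contains exactly one of $\theta$ and $-\theta$ for each $\theta\ne0$, does not contain $0$, and is invariant under multiplication by positive elements of $K$. Put
\[
m=\sum_{\theta\in\Theta}a(\theta)^2,\qquad
\Lambda=\sum_{\theta\in\Theta}a(\theta)a(\lambda\theta)a(\mu\theta).
\]
Bessel's inequality gives $m\le\alpha(1-\alpha)/2$.

\begin{Lemma}\label{L1}
The averages of $I(d)$ along a F\o lner sequence of $K$ converge to a number that is at least $\alpha^3-2\Lambda$.
\end{Lemma}

\begin{proof}
For bounded functions $f_1$ and $f_2$, let $u_d=S_{-\mu d}f_1\cdot S_{\lambda d}f_2$. As $\lambda+\mu=1$, the mean ergodic theorem shows that the averages of $\langle u_{d+h},u_d\rangle$ over $d$ tend to
\[
\langle S_{-\mu h}f_1,f_1\rangle\,\langle S_{\lambda h}f_2,f_2\rangle .
\]
As a function of $h$, this is the Fourier transform of the convolution of two dilated spectral measures. If $f_1$ or $f_2$ is orthogonal to all eigenfunctions, then the convolution has no atoms. In this case, the averages of $u_d$ tend to $0$ in $L^2$ by van der Corput's lemma.

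We may therefore replace $f$ in the first and third factors of $I(d)$ by $\sum_\theta f_\theta$, which is a conditional expectation of $f$ and so is bounded. The integral is continuous in these two factors with respect to the $L^2$-norm, uniformly in $d$, so we may expand both sums.

The term containing $f_\xi$ and $f_\eta$ survives the averaging only if $\mu\xi=\lambda\eta$. Equivalently, $\xi=\lambda\theta$ and $\eta=\mu\theta$, where $\theta=\xi+\eta$. Then $f_\xi f_\eta$ lies in the eigenspace of $\theta$, and the term has absolute value $a(\theta)a(\lambda\theta)a(\mu\theta)$. The term with $\theta=0$ equals $\alpha^3$.
\end{proof}

\begin{Lemma}\label{L2}
If $m>0$, then $\Lambda<m^{3/2}/2$. If $\lambda\notin\{\mu,\mu^{3/2},\mu^2,\mu^3\}$, then $\Lambda\le m^{3/2}/4$.
\end{Lemma}

\begin{proof}
Join each $\theta\in\Theta$ to $\lambda\theta$. The components of this graph are two-way infinite paths, which we call \textit{rows}. Fix a bipartition of the graph, and let $m_0$ and $m_1$ be the sums of $a(\theta)^2$ over its two classes. By the Cauchy--Schwarz inequality,
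\[
\Lambda^2\le m\sum_{\theta\in\Theta}a(\theta)^2a(\lambda\theta)^2\le m\cdot m_0m_1\le m^3/4 .
\]
Suppose that $m>0$ and equality holds throughout. Then the support of $a$ in $\Theta$ meets both classes and spans a complete bipartite graph, so it is finite. Also, $a(\theta)a(\lambda\theta)$ is a fixed positive multiple of $a(\mu\theta)$. Hence the support is closed under division by $\mu$, so it is infinite. This contradiction proves the first statement.

For the second one, let $m_R$ be the sum of $a(\theta)^2$ over a row $R$. The same estimate shows that $R$ contributes at most $m_R\sqrt{m_{\mu R}}/2$ to $\Lambda$. By the Cauchy--Schwarz inequality again,
\[
\Lambda^2\le\frac m4\sum_Rm_Rm_{\mu R}.
\]
Since $\lambda\le\mu$, our assumption means that none of $\mu,\mu^2,\mu^3$ is an integer power of $\lambda$. So the graph that joins each row $R$ to $\mu R$ consists of infinite paths or cycles of length at least $4$.

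The Motzkin--Straus theorem~\cite{MS} states that if the vertices of a triangle-free graph have non-negative weights with sum $m$, then the products of the weights along the edges have sum at most $m^2/4$. Applying it to finite subgraphs, we get $\Lambda^2\le m^3/16$.
\end{proof}

If $r=3$, then $\alpha\ge1/3$, and thus $m\le\alpha^2$. Lemma~\ref{L2} gives $2\Lambda<\alpha^3$, which is also clear if $m=0$. If $r=4$, then $m\le3\alpha^2/2$. Outside the four exceptional cases, we get
\[
2\Lambda\le\sqrt{27/32}\,\alpha^3<\alpha^3 .
\]
In both situations, Lemma~\ref{L1} shows that $I(d)>0$ for some $d$. This proves Theorem~\ref{three} and the first part of Theorem~\ref{four}.

\medskip

For the second part, consider the half-open hexagon and the lattice
\[
H=\{(u,v):u,\ v,\ u+v\in[-1/6,1/6)\},\qquad
\mathcal L=\{(i/6,j/6):i,j\in\Z,\ i\equiv j\!\!\pmod3\}.
\]
The translates of $H$ by $\mathcal L$ tile the plane, and $\Z^2$ is a sublattice of $\mathcal L$ of index $12$. Put $u(x)=x/(2\mu)$ and $v(x)=x/(2\lambda)$. Color $x\in\R$ by the class in $\mathcal L/\Z^2$ of the center of the tile containing $(u(x),v(x))$.

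Equation \eqref{eq} can be written as
\[
u(x)+v(z)-\big(u(y)+v(y)\big)=1/2 .
\]
If $x,y,z$ have the same color, then the contributions of the centers to the left-hand side add up to an integer. The remainder lies strictly between $-1/2$ and $1/2$. So there is no monochromatic solution, and Theorem~\ref{four} follows.

\section{Four points}\label{S3}

\subsection{K\v r\'\i\v z's theorem}

K\v r\'\i\v z's theorem is often quoted for transitive sets. We need its general form, which handles several orbits at once.

\begin{Theorem}[K\v r\'\i\v z~\cite{Kriz}]\label{kriz}
Let $X$ be a finite subset of a Euclidean space, and let $G$ be a solvable group of isometries of $X$. For every $r$, there exists $n$ such that every $r$-coloring of $\R^n$ contains an isometric copy of $X$ in which each $G$-orbit is monochromatic.
\end{Theorem}

\subsection{Proof of Theorem~\ref{l4}}

Let $G$ be generated by the signed permutations of the coordinates of $\R^4$ and by the reflection
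\[
\x\mapsto\x-\tfrac12(x_1+x_2+x_3+x_4)(1,1,1,1).
\]
This is the Weyl group of type $F_4$. Its order is $2^7\cdot3^2$, so it is solvable. Let $X$ be the union of the following seven orbits, indexed by the squared norm:
\begin{align*}
O_1&\ni(1,0,0,0),\ \tfrac12(1,1,1,1); & O_2&\ni(1,1,0,0);\\
O_3&\ni(1,1,1,0),\ \tfrac12(3,1,1,1); & O_5&\ni(2,1,0,0),\ \tfrac12(3,3,1,1);\\
O_6&\ni(2,1,1,0); & O_7&\ni(2,1,1,1),\ \tfrac12(3,3,3,1),\ \tfrac12(5,1,1,1);\\
O_9&\ni(2,2,1,0),\ \tfrac12(5,3,1,1).
\end{align*}
Up to a signed permutation, each half-integer vector here is the reflection of the integer vector listed with it, except that $\frac12(5,1,1,1)$ comes from $(2,1,1,-1)$.

By Theorem~\ref{kriz}, it is enough to find a monochromatic $l_4$ in every red-blue coloring of $X$ that is constant on each orbit. Suppose that there is none, and that $O_1$ is red.

First consider the progressions $(t,\mathbf w)$, where $t=-\frac32,-\frac12,\frac12,\frac32$. For
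\[
\mathbf w=\tfrac12(1,1,1),\quad\tfrac12(3,1,1),\quad\tfrac12(3,3,1),\quad\tfrac12(5,1,1),
\]
they lie in $O_1\cup O_3$, $O_3\cup O_5$, $O_5\cup O_7$ and $O_7\cup O_9$, respectively. Hence $O_3$ is blue, while $O_5$ and $O_9$ are red.

Now let $t=-1,0,1,2$. For $\mathbf w=(1,0,0)$, the progression lies in $O_1\cup O_2\cup O_5$, so $O_2$ is blue. For $\mathbf w=(2,1,0)$, it lies in $O_5\cup O_6\cup O_9$, so $O_6$ is blue. For $\mathbf w=(1,1,0)$, it lies in $O_2\cup O_3\cup O_6$ and is therefore blue, a contradiction.

\section{Concluding remarks}\label{S4}

\noindent\textbf{Five points.}
By Theorems~\ref{old}, \ref{three} and~\ref{l4}, the least number of colors that avoids $l_m$ in all dimensions is $4$ for $m=3$, $3$ for $m=4$, and $2$ for $m\ge6$. For $m=5$, it is $2$ or $3$, and we could not decide which. Our proof of Theorem~\ref{transfer} does not extend to longer progressions, because Claim~\ref{C1} allows us to prescribe only two entries.

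\medskip
\noindent\textbf{Tightness of Theorem~\ref{four}.}
The exception $\lambda=\mu$ is necessary. We do not know whether the other three are. The least number of colors that suffices for every collinear triple is between $5$ and $12$. By Theorem~\ref{transfer}, finding it is a question about equation \eqref{eq} alone.

\medskip
\noindent\textbf{Quantitative bounds.}
Since we use ultrafilters, we get no explicit bound on the dimension in Theorem~\ref{three}. What is the least $n$ with $\R^n\xrightarrow{3}l_3$? Does one dimension work for all three-point sets?

\end{document}
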